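\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{discussion}[theorem]{Discussion}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rk}{\mathrm{rk}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfV}{\mathbf{V}}

\begin{document}

\title{Borel sets with arbitrarily large squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 03E35, 03E15; Secondary: 03E05, 03C55, 03C75}

\begin{abstract}
Shelah defined a cardinal $\lambda_{\omega_1}(\aleph_0)$ which governs the passage from large squares to perfect squares in Borel sets. He showed that it is a limit cardinal of cofinality $\aleph_1$, and asked whether it must be $\aleph_{\omega_1}$. We prove that it can be any limit cardinal of cofinality $\aleph_1$, together with $\MA$ and a larger continuum. No large cardinals are used.

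It follows that the continuum can have any value while some $F_\sigma$ set contains a square of size continuum and no perfect square. It also follows that Shelah's conjecture on the Hanf number of $L_{\omega_1,\omega}$ below the continuum is independent of ZFC.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\centerline{Annotated Content}
\medskip

\noindent \S0 \quad Introduction
\begin{quote}
[The results, their background, and notation.]
\end{quote}

\noindent \S1 \quad The rank and colourings of triples
\begin{quote}
[A resolution of $\lambda$ gives each triple a finite list of colours. It yields a model on $\lambda$ in which all triples have finite rank (\ref{finite}). Bounds on ranks can be composed (\ref{compose}).]
\end{quote}

\noindent \S2 \quad The forcing
\begin{quote}
[We add a resolution of a given cardinal (\ref{generic}). The forcing, and suitable products of such forcings, preserve cofinalities (\ref{preserve}).]
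\end{quote}

\noindent \S3 \quad The possible values
\begin{quote}
[Already $\lambda_{\omega+3}(\aleph_0)$ can be arbitrarily large (\ref{fixed}). We determine the possible values of $\lambda_{\kappa^+}(\kappa)$ for each $\kappa$ (\ref{values}).]
\end{quote}

\noindent \S4 \quad Borel sets and models
\begin{quote}
[We deduce the results on squares and on $L_{\omega_1,\omega}$, and say what is left open.]
\end{quote}

\section{Introduction}

Consider two statements about an infinite cardinal $\mu$:
\begin{enumerate}
\item[$\otimes_\mu$] every Borel subset of ${}^\omega2\times{}^\omega2$ containing a $\mu$-square contains a perfect square;
\item[$\otimes'_\mu$] every sentence of $L_{\omega_1,\omega}$ with a model of cardinality $\mu$ has a model of cardinality $2^{\aleph_0}$.
\end{enumerate}
Shelah \cite{Sh522} defined cardinals $\lambda_\alpha(\kappa)$ from a rank on models (see \ref{rank}), and proved both statements for $\mu\ge\lambda_{\omega_1}(\aleph_0)$. For smaller $\mu$ he forced a counterexample to $\otimes_\mu$ by a c.c.c.\ forcing. The reach of this theorem therefore depends on the value of $\lambda_{\omega_1}(\aleph_0)$. Our main result (\ref{main}) is:
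\begin{enumerate}
\item[$(*)_1$] Assume $\GCH$. Let $\Theta$ be a limit cardinal of cofinality $\aleph_1$, and let $\chi>\Theta$ be regular. In some cofinality preserving extension we have $\MA$, $2^{\aleph_0}=\chi$ and
\[
\lambda_{\omega_1}(\aleph_0)=\min\{\mu:\otimes_\mu\}=\min\{\mu:\otimes'_\mu\}=\Theta .
\]
\end{enumerate}
This is the whole range: by \cite{Sh522}, $\lambda_{\omega_1}(\aleph_0)$ is always a limit cardinal of cofinality $\aleph_1$. Again over a model of $\GCH$ and preserving cofinalities, we can force each of the following.
\begin{enumerate}
\item[$(*)_2$] The continuum is a prescribed cardinal of uncountable cofinality, and some $F_\sigma$ set contains a $2^{\aleph_0}$-square but no perfect square (\ref{cont}).
\item[$(*)_3$] $\lambda_{\omega+3}(\aleph_0)$ exceeds a prescribed cardinal (\ref{fixed}).
\item[$(*)_4$] For a given infinite $\kappa$, the cardinal $\lambda_{\kappa^+}(\kappa)$ is a prescribed limit cardinal of cofinality $\kappa^+$ (\ref{values}).
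\end{enumerate}
In $(*)_3$ the index cannot be lowered to $\omega+1$. We do not know whether it can be lowered to $\omega+2$. The cardinal in $(*)_4$ is the one used in \cite{Sh522} for $\kappa$-Souslin sets.

The bounds $\aleph_{\omega_1}\le\lambda_{\omega_1}(\aleph_0)\le\beth_{\omega_1}$ are from \cite{Sh522}. Whether the first is an equality is the main question left there; it reappears as \cite[Question 1.27]{Sh702}. Kubi\'s and Shelah \cite{KS} constructed universal $F_\sigma$ examples of each countable rank, and Ros{\l}anowski and Shelah \cite{RS} applied the rank to translates of Borel sets. These constructions work below $\lambda_{\omega_1}(\aleph_0)$, so the sizes they were known to reach are the $\aleph_\alpha$ with $\alpha<\omega_1$.

The assertion that $\aleph_{\omega_1}<2^{\aleph_0}$ implies $\otimes'_{\aleph_{\omega_1}}$ is known as Shelah's conjecture. It holds after adding many Cohen reals to a model of $\GCH$; this is due to Shelah and, independently, to Hrushovski and Veli\v{c}kovi\'c (see \cite[\S0]{Sh522}). Using Kurepa trees, Sinapova and Souldatos \cite{SS} showed that the variant with $2^{\aleph_1}$ in place of $2^{\aleph_0}$ can fail. Marangelis \cite{Ma} treated higher cardinals, and lists the consistency of the failure of the conjecture itself as open. Any $\Theta>\aleph_{\omega_1}$ in $(*)_1$ gives this failure.

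We describe the method. The lower bound in \cite{Sh522} spends one unit of rank on each successor cardinal, which is why it stops at $\aleph_{\omega_1}$. Here each triple descends from $\lambda$ to $\aleph_0$ along its own finite list of cardinals, and its rank is bounded in terms of the length of the list. The lists are forced by conditions with one component for each successor cardinal. This layout follows Baumgartner's thinning out of almost disjoint families \cite[\S6]{Ba}; see also Zapletal \cite{Za} for families of functions. Giving unused colours to the new sets in an amalgamation is as in the proof of \cite[1.13]{Sh522}. What we add is the notion of a resolution, the promises which make the generic object a resolution, and the composition of ranks.

\subsection{Notation}
A $\mu$-square is a set $A\times A$ with $A\subseteq{}^\omega2$ and $|A|=\mu$; it is a perfect square if $A$ is perfect. Pairs and triples are unordered unless we say otherwise, and $\triangle$ is symmetric difference. In unions we identify a finite sequence with its range. In forcing, $p\le q$ means that $q$ is stronger. A forcing is $\kappa$-complete if increasing sequences of length $<\kappa$ have upper bounds.

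\section{The rank and colourings of triples}

\begin{definition}\label{rank}
Let $M$ be a model, $\kappa$ an infinite cardinal, and $w\subseteq M$ finite and non-empty.

\noindent 1) A \emph{test} for $w$ is a pair $(a,\varphi)$, where $a\in w$ and $\varphi(y)$ is a quantifier free formula, with parameters from $w\setminus\{a\}$, which $a$ satisfies. An \emph{answer} to the test is an element of $M\setminus w$ satisfying $\varphi$.

\noindent 2) We define $\rk(w,M;\kappa)\ge\alpha$ by induction on $\alpha$. For $\alpha=0$ it means that every test for $w$ has more than $\kappa$ answers. For $\alpha=\beta+1$ it means that every test for $w$ has an answer $b$ with $\rk(w\cup\{b\},M;\kappa)\ge\beta$. For limit $\alpha$ it means $\rk(w,M;\kappa)\ge\beta$ for all $\beta<\alpha$. So the rank is $-1$, an ordinal, or $\infty$. Let
\[
\rk(M;\kappa)=\sup_w\,(\rk(w,M;\kappa)+1).
\]

\noindent 3) $\lambda_\alpha(\kappa)$ is the first $\lambda\ge\kappa$ such that $\rk(M;\kappa)\ge\alpha$ for every model $M$ of cardinality $\lambda$ with at most $\kappa$ symbols.

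\noindent 4) We define $r(w,M)$ and $r(M)$ as in (2), except that $r(w,M)\ge0$ always holds.
\end{definition}

Part (2) is the rank $\rk^0$ of \cite[1.1]{Sh522}. The variant $r$ is more convenient for us. It is absolute between transitive models of ZFC, and
\[
r(w,M)\le\beta\iff\text{for some test for $w$, every answer $b$ has } r(w\cup\{b\},M)<\beta .
\]
A test with this property for $\beta=r(w,M)$ is called a \emph{witness} for $w$.

\begin{fact}[Shelah {\cite[1.2, 1.5, 1.8, 1.10]{Sh522}}]\label{old}
Let $\kappa$ be an infinite cardinal.

\noindent 1) Every model $M$ of cardinality $\ge\lambda_\alpha(\kappa)$ with at most $\kappa$ symbols has $\rk(M;\kappa)\ge\alpha$.

\noindent 2) The sequence $\langle\lambda_\alpha(\kappa):0<\alpha\le\kappa^+\rangle$ is strictly increasing and continuous. So $\lambda_{\kappa^+}(\kappa)$ is a limit cardinal of cofinality $\kappa^+$.

\noindent 3) If $\bfQ$ is a $\kappa^+$-c.c.\ forcing, possibly trivial, then $\bfQ$ forces $\lambda_{\kappa^+}(\kappa)\le(\beth_{\kappa^+}(\kappa))^{\bfV}$.

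\noindent 4) $\lambda_\omega(\aleph_0)=\aleph_\omega$.
\end{fact}

\begin{claim}\label{basic}
1) If $w\subseteq w'$ then $r(w',M)\le r(w,M)$.

\noindent 2) $\rk(M;\kappa)\le r(M)$.

\noindent 3) A model $M$ with at most $\kappa$ symbols has an expansion $M'$, with at most $\kappa$ symbols, such that $r(M')\le1+\rk(M;\kappa)$.

\noindent 4) For $\lambda\ge\kappa$ we have $\lambda<\lambda_{\kappa^+}(\kappa)$ iff some model $M$ on $\lambda$ with at most $\kappa$ symbols has $r(M)<\kappa^+$.
\end{claim}

\begin{proof}
Parts (1) and (2) are proved by induction. For (1), a test for $w$ is a test for $w'$, and its answers as a test for $w'$ are also answers as a test for $w$.

For (3), add relations $R_{\varphi,i}(y,\bar z)$, for $i<\kappa$ and quantifier free $\varphi(y,\bar z)$ in the vocabulary of $M$. Choose them so that if $\varphi(y,\bar b)$ has at most $\kappa$ solutions, then each solution is the only solution of some $R_{\varphi,i}(y,\bar b)$. If $\rk(w,M;\kappa)=-1$, then in $M'$ some test for $w$ has no answer, so $r(w,M')=0$. By induction on $\beta$ it follows that $r(w,M')\ge1+\beta$ implies $\rk(w,M;\kappa)\ge\beta$.

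Part (4) follows from (2), (3) and \ref{old}(1).
\end{proof}

\begin{definition}\label{res}
Let $\kappa,\lambda$ be infinite cardinals. Suppose that to each $w\in[\lambda]^3$ we assign a number $m(w)<\omega$, colours $s_0(w),\dots,s_{m(w)}(w)$, and pairs $x_1(w),\dots,x_{m(w)}(w)\in[w]^2$. Write $w\sim_jw'$ if $j\le m(w),m(w')$ and $s_l(w)=s_l(w')$ for all $l\le j$. The assignment is a \emph{$\kappa$-resolution of $\lambda$} if:
\begin{enumerate}
\item[(a)] $s_0$ takes at most $\kappa$ values;
\item[(b)] the map $w\mapsto s_{m(w)}(w)$ is one-to-one;
\item[(c)] if $j<m(w),m(w')$, $w\sim_jw'$ and $x_{j+1}(w)=x_{j+1}(w')$, then $w\sim_{j+1}w'$;
\item[(d)] for each $x\in[\lambda]^2$ the following set has cardinality at most $\kappa$:
\[
D(x)=\{s_j(w): j<\omega,\ w,w'\in[\lambda]^3,\ w\triangle w'=x,\ w\sim_jw'\}.
\]
\end{enumerate}
\end{definition}

By (c), the next colour of a triple is determined by the earlier colours and two of its points. By (d), colours which survive the exchange of one point for another can be named using these two points. We use the two facts alternately.

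\begin{theorem}\label{finite}
If $\lambda$ has a $\kappa$-resolution, then there is a model $M$ on $\lambda$, with at most $\kappa$ relations, such that $r(w,M)\le m(w)$ for every triple $w$. Hence $r(M)\le\omega+2$.
\end{theorem}

\begin{proof}
Let $\bar a=(a_0,a_1,a_2)$ enumerate a triple $w$. The \emph{shape} of $\bar a$ is
\[
(m(w),s_0(w),t_1,\dots,t_{m(w)}),\qquad\text{where } x_j(w)=w\setminus\{a_{t_j}\}.
\]
There are at most $\kappa$ shapes. For each pair $x$ choose a one-to-one $h_x:D(x)\to\kappa$. The model $M$ has, for each shape, the set of ordered triples of that shape. For $l<\omega$ and $\xi<\kappa$ it also has the relation $R_{l,\xi}(a_0,a_1,a_2,b,b')$, which says that $h_{\{b,b'\}}(s_l(\{a_0,a_1,a_2\}))$ is defined and equal to $\xi$.

Fix a shape $S=(m,s,t_1,\dots,t_m)$. For $j\le m$, call a finite set $u$ \emph{$j$-good} if there are $\bar a,\bar a'$ from $u$, both of shape $S$, which differ in exactly one place and whose ranges $w,w'$ satisfy $w\sim_jw'$. We prove by downward induction on $j\le m$:
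\begin{enumerate}
\item[$\boxplus_j$] if $u$ is $j$-good then $r(u,M)<m-j$.
\end{enumerate}
By \ref{res}(b) no set is $m$-good, so $\boxplus_m$ holds. Let $j<m$, and let $\bar a,\bar a'$ show that $u$ is $j$-good. Let $i$ be the place where they differ, and let $t=t_{j+1}$.

\smallskip\noindent\underline{Case 1}: $t=i$.
Then $x_{j+1}(w)=x_{j+1}(w')$. By \ref{res}(c), $u$ is $(j+1)$-good, and $\boxplus_{j+1}$ applies.

\smallskip\noindent\underline{Case 2}: $t\ne i$.
Let $x=\{a_i,a'_i\}=w\triangle w'$. For $l\le j$ we have $s_l(w)\in D(x)$; let $\xi_l=h_x(s_l(w))$. Write $\bar a[y]$ for $\bar a$ with $y$ in place $t$, and let $\varphi(y)$ be
\[
\text{``$\bar a[y]$ has shape $S$''}\ \wedge\ \bigwedge_{l\le j}R_{l,\xi_l}(\bar a[y],a_i,a'_i).
\]
The point $a_t=a'_t$ is not among the parameters, so $(a_t,\varphi)$ is a test for $u$. Let $b$ be an answer, and let $w''$ be the range of $\bar a[b]$. Since $h_x$ is one-to-one, $w\sim_jw''$. Since the shapes agree, $x_{j+1}(w)=x_{j+1}(w'')$. By \ref{res}(c), $\bar a$ and $\bar a[b]$ show that $u\cup\{b\}$ is $(j+1)$-good. Thus every answer $b$ has $r(u\cup\{b\},M)<m-j-1$, and so $r(u,M)\le m-j-1$.

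\smallskip
Now let $(a_0,a_1,a_2)$ have shape $S$ and range $w$. Consider the test consisting of $a_0$ and the formula ``$(y,a_1,a_2)$ has shape $S$''. For any answer $b$, the set $w\cup\{b\}$ is $0$-good. Hence $r(w,M)\le m$.

So all triples have finite rank. Then pairs have rank $\le\omega$ and singletons have rank $\le\omega+1$. By \ref{basic}(1), $r(M)\le\omega+2$.
\end{proof}

The next claim reduces the number of symbols.

\begin{claim}\label{compose}
Let $\kappa\le\chi$ be infinite. Let $M$ be a model on $\lambda$ with at most $\chi$ symbols, and $N$ a model on $\chi$ with at most $\kappa$ symbols. Assume that $\alpha=r(M)$ and $\beta=r(N)$ are below $\kappa^+$. Then some model $M^*$ on $\lambda$ with at most $\kappa$ symbols has $r(M^*)\le\beta\cdot\alpha$.
\end{claim}

\begin{proof}
Give the quantifier free formulas of the vocabulary of $M$ distinct indices below $\chi$. Let $a,\bar b$ be a finite sequence from $\lambda$ without repetitions, with $\bar b$ possibly empty. For $\gamma<\alpha$, let $P_\gamma(a,\bar b)$ mean that $r(\bar b\cup\{a\},M)=\gamma$ and that $\bar b\cup\{a\}$ has a witness of the form $(a,\varphi(y,\bar b))$. In this case let $c(a,\bar b)$ be the index of one such $\varphi(y,\bar z)$.

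The model $M^*$ has the relations $P_\gamma$ in every arity. For each quantifier free $\psi$ in the vocabulary of $N$, and each length of $\bar z$, it also has the relation
\[
\text{``$c(y_0,\bar z),\dots,c(y_n,\bar z)$ are defined and satisfy $\psi$ in $N$''.}
\]
We prove the following.
\begin{enumerate}
\item[$\boxplus$] Suppose $X$ is finite and non-empty, $P_\gamma(a,\bar b)$ holds for all $a\in X$, and $c(\cdot,\bar b)$ maps $X$ one-to-one onto $Y$. Then
\[
r(\bar b\cup X,M^*)\le\beta\cdot\gamma+r(Y,N).
\]
\end{enumerate}
Every finite non-empty $w$ has the form $\bar b\cup\{a\}$ with $P_\gamma(a,\bar b)$, where $\gamma=r(w,M)$. So $\boxplus$ gives $r(w,M^*)<\beta\cdot(\gamma+1)\le\beta\cdot\alpha$, which suffices.

We use induction on $\delta=\beta\cdot\gamma+r(Y,N)$. Choose $a\in X$ and $\psi$ such that $(c(a,\bar b),\psi)$ is a witness for $Y$ in $N$. Let $\varphi^*(y)$ say that $P_\gamma(y,\bar b)$ holds, that $c(y,\bar b)$ satisfies $\psi$, and that $c(y,\bar b)\ne c(d,\bar b)$ for all $d\in X\setminus\{a\}$. The parameters of $\psi$ are among these $c(d,\bar b)$, so $(a,\varphi^*)$ is a test for $\bar b\cup X$ in $M^*$. Let $a'$ be an answer. We must show that $r(\bar b\cup X\cup\{a'\},M^*)<\delta$.

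Suppose first that $c(a',\bar b)\ne c(a,\bar b)$. Then $c(a',\bar b)$ is an answer to the witness for $Y$, so $r(Y\cup\{c(a',\bar b)\},N)<r(Y,N)$. The induction hypothesis applies to $X\cup\{a'\}$.

Suppose now that $c(a',\bar b)=c(a,\bar b)$. Then $a'$ is an answer to a witness for $\bar b\cup\{a\}$ in $M$. So $w'=\bar b\cup\{a,a'\}$ has $\gamma':=r(w',M)<\gamma$. Write $w'=\bar b'\cup\{a''\}$ with $P_{\gamma'}(a'',\bar b')$. The bound in $\boxplus$ for $\bar b'$ and $\{a''\}$ is below $\beta\cdot(\gamma'+1)\le\delta$. By the induction hypothesis $r(w',M^*)<\delta$, and \ref{basic}(1) finishes the proof.
\end{proof}

\begin{conclusion}\label{step}
If $\kappa\le\chi<\lambda_{\kappa^+}(\kappa)$ and $\lambda\ge\chi$ has a $\chi$-resolution, then $\lambda<\lambda_{\kappa^+}(\kappa)$.
\end{conclusion}

\begin{proof}
Take $M$ from \ref{finite} and $N$ from \ref{basic}(4). Apply \ref{compose}, and then \ref{basic}(4) again.
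\end{proof}

\section{The forcing}

In this section the ground model satisfies $\GCH$.

\begin{notation}
A \emph{level} is $\aleph_0$ or an infinite successor cardinal. For a level $\theta$ we have $\theta^{<\theta}=\theta$, and there are fewer than $\theta$ levels $\le\theta$. Let $C_\theta=\{\theta\}\times\theta$, and let $C_{\le\theta}$ be the union of the $C_\nu$ for levels $\nu\le\theta$.

Fix levels $\kappa\le\lambda$ with $\lambda$ uncountable, and let $L$ be the set of levels in $[\kappa,\lambda^+]$. Fix a one-to-one $e^*:[\lambda]^3\to C_{\lambda^+}$, and let $\pi^*(w)$ consist of the first two elements of $w$.
\end{notation}

\begin{definition}\label{forcing}
1) A condition in $\bfP(\kappa,\lambda)$ is a sequence $p=\langle(u_\theta,e_\theta,\pi_\theta):\theta\in L\rangle$ such that:
\begin{enumerate}
\item[(a)] the sets $u_\theta$ increase with $\theta$, $|u_\theta|<\theta$, and $u_{\lambda^+}=\lambda$; for each $a<\lambda$, the first $\theta$ with $a\in u_\theta$ is $\kappa$ or has the form $\nu^+$ with $\nu\in L$;
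\item[(b)] $e_\theta$ and $\pi_\theta$ are functions on $[u_\theta]^3$ with $\pi_\theta(w)\in[w]^2$, and $e_{\lambda^+}=e^*$, $\pi_{\lambda^+}=\pi^*$;
\item[(c)] if $w\in[u_\theta]^3$, then $e_\theta(w)\in C_\sigma$ for some $\sigma\ge\theta$ in $L$, and $(e_\nu(w),\pi_\nu(w))$ is the same for all $\nu\in L\cap[\theta,\sigma]$;
\item[(d)] for each triple $w$, the set $\{e_\theta(w):\theta\in L,\ w\subseteq u_\theta\}$ is finite;
\item[(e)] if $\theta\le\lambda$, $w,w'\in[u_\theta]^3$, $e_\theta(w)=e_\theta(w')$ and $\pi_{\theta^+}(w)=\pi_{\theta^+}(w')$, then $e_{\theta^+}(w)=e_{\theta^+}(w')$.
\end{enumerate}
We add a superscript $p$ when needed.

\noindent 2) For $\theta\in L$ and $x\in[u_\theta]^2$ we define three sets, with $w,w'$ ranging over $[u_\theta]^3$:
\begin{align*}
H_\theta(x)&=\{e_\theta(w):\pi_\theta(w)=x\},\\
D_\theta(x)&=\{e_\sigma(w):\theta\le\sigma\in L,\ w\triangle w'=x,\\
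&\hspace{6em} e_\nu(w)=e_\nu(w')\text{ for all }\nu\in L\cap[\theta,\sigma]\},\\
T_\theta(x)&=\{(e_\theta(w),e_{\theta^+}(w)):\pi_{\theta^+}(w)=x\}\qquad(\text{for }\theta\le\lambda).
\end{align*}

\noindent 3) We say that $q$ \emph{extends $p$ at} $\theta\in L$ if $u^p_\theta\subseteq u^q_\theta$, $e^p_\theta\subseteq e^q_\theta$, $\pi^p_\theta\subseteq\pi^q_\theta$, and
\[
H^q_\theta(x)=H^p_\theta(x),\quad D^q_\theta(x)=D^p_\theta(x)\qquad\text{for all }x\in[u^p_\theta]^2 .
\]
Let $p\le q$ if this holds for all $\theta\in L$.

\noindent 4) Let $\theta$ be any level. We say that $q$ \emph{extends $p$ above} $\theta$ if it extends $p$ at every $\nu>\theta$ in $L$. Let $p\le_\theta q$ if $p\le q$ and $p,q$ have the same components at all levels $\le\theta$. Let $p*_\theta q$ have the components of $p$ at levels $\le\theta$, and those of $q$ at levels $>\theta$.
\end{definition}

The three sets in (2) have cardinality $<\theta$; for $D_\theta(x)$ this uses (d). Clause (e) says that each $T_\theta(x)$ is a function. The weakest condition has $u_\theta=\varnothing$ for all $\theta\le\lambda$. A condition is determined by fewer than $\lambda$ choices from a fixed set of cardinality $\lambda$, so $|\bfP(\kappa,\lambda)|\le\lambda$. We will often use the following observation.
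\begin{enumerate}
\item[$\odot$] The sets $H_\theta(x)$, $D_\theta(x)$, $T_\theta(x)$, and clauses (c), (e) for $\theta$, depend only on $u_\theta$ and on the values $e_\nu(w),\pi_\nu(w)$ for $w\in[u_\theta]^3$ and $\nu\ge\theta$.
\end{enumerate}

\begin{claim}\label{easy}
1) If $q$ extends $p$ above $\theta$, then $p*_\theta q$ is a condition and $p\le_\theta p*_\theta q$.

\noindent 2) Suppose $\langle p_\xi:\xi<\delta\rangle$ is increasing, $\delta>0$, and $|\bigcup_\xi u^{p_\xi}_\nu|<\nu$ for all $\nu\in L$. Then the componentwise union is a condition and an upper bound. In particular, $\bfP(\kappa,\lambda)$ is $\kappa$-complete, and a $\le_\theta$-increasing sequence of length $<\theta^+$ has a $\le_\theta$-upper bound.

\noindent 3) In any condition, if $\nu\le\theta\le\lambda$ are in $L$ and $x\in[u_\nu]^2$, then
\begin{gather*}
H_\nu(x)\subseteq C_{\le\theta}\cup H_{\theta^+}(x),\qquad
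D_\nu(x)\subseteq C_{\le\theta}\cup D_{\theta^+}(x),\\
T_\nu(x)\subseteq(C_{\le\theta}\cup H_{\theta^+}(x))^2 .
\end{gather*}
\end{claim}

\begin{proof}
1) We may assume $\kappa\le\theta\le\lambda$. Let $p'=p*_\theta q$. A point of $u^p_\theta$ first appears in $p'$ where it does in $p$. Any other point first appears at $\theta^+$, or where it does in $q$. This gives (a), and (b) is clear. A triple from $u^p_\theta$ has the same values in $p'$ as in $p$, and the values of any other triple are among its values in $q$. This gives (d). The data listed in $\odot$ for a level $\nu$ are those of $p$ if $\nu\le\theta$, and those of $q$ if $\nu>\theta$. This gives (c), (e) and $p\le_\theta p'$.

2) Let $q$ be the union. The first level of a point in $q$ is its first level in some $p_\xi$, so (a) holds, and (b) is clear. If $w,w'\in[u^q_\nu]^3$, then $w,w'\subseteq u^{p_\xi}_\nu$ for all large $\xi$. For such $\xi$, all their values at levels $\ge\nu$ are already given by $p_\xi$. This yields (c) and (e). It yields (d) when $\nu$ is least with $w\subseteq u^q_\nu$. It also shows that each member of $H^q_\nu(x)$ or $D^q_\nu(x)$ lies in the corresponding set of $p_\xi$ for all large $\xi$. So $q$ is an upper bound. The last sentence of (2) holds because levels are regular.

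3) By (c), if $\sigma\le\theta$ and $e_\sigma(w)\notin C_{\le\theta}$, then $e_{\theta^+}(w)=e_\sigma(w)$ and $\pi_{\theta^+}(w)=\pi_\sigma(w)$. This gives the inclusion for $H$.

Let $w,w',\sigma$ put $e_\sigma(w)\notin C_{\le\theta}$ into $D_\nu(x)$. If $\sigma>\theta$, they also put it into $D_{\theta^+}(x)$. If $\sigma\le\theta$, then $e_{\theta^+}(w)=e_\sigma(w)=e_\sigma(w')=e_{\theta^+}(w')$, so again it lies in $D_{\theta^+}(x)$.

Finally, the second coordinate of a member of $T_\nu(x)$ lies in $H_{\nu^+}(x)\subseteq C_{\le\theta}\cup H_{\theta^+}(x)$. By (c), the first coordinate lies in $C_\nu$ or equals the second.
\end{proof}

\begin{definition}
Let $\theta\le\lambda$ be in $L$ and let $v\subseteq u^p_\theta$. The \emph{$\theta$-trace of $p$ on $v$} consists of the following, for all $\nu\le\theta$ in $L$:
\begin{enumerate}
\item[(i)] the set $u_\nu\cap v$;
\item[(ii)] the restrictions of $e_\nu$ and $\pi_\nu$ to $[u_\nu\cap v]^3$;
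\item[(iii)] the sets $H_\nu(x)$, $D_\nu(x)$, $T_\nu(x)$, as functions of $x\in[u_\nu\cap v]^2$.
\end{enumerate}
\end{definition}

The next claim is where triples are needed. A new triple contains a new pair, and nothing has yet been promised about that pair.

\begin{claim}\label{amalg}
Let $\theta\le\lambda$ be in $L$. Suppose that $q^0,q^1$ have the same components at all levels $>\theta$, and the same $\theta$-trace on $v=u^{q^0}_\theta\cap u^{q^1}_\theta$. Then they have a common upper bound.
\end{claim}

\begin{proof}
We use the superscripts $0,1$ for $q^0,q^1$. Let $q$ agree with both conditions at levels $>\theta$. For $\nu\le\theta$ let $u_\nu=u^0_\nu\cup u^1_\nu$. By (i), $u_\nu\cap u^\ell_\theta=u^\ell_\nu$ for $\ell=0,1$.

Call a subset of $u_\theta$ \emph{mixed} if it is contained in neither $u^0_\theta$ nor $u^1_\theta$. A triple from $u_\nu$ which is not mixed lies in some $u^\ell_\nu$, and it keeps its values from $q^\ell$. By (ii) there is no conflict.

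Fewer than $\theta$ elements of $C_\theta$ occur as values in $q^0$ or $q^1$, since by (c) they all occur at level $\theta$. So we can give the mixed triples $w$ distinct colours $c_w\in C_\theta$ occurring in neither condition. For each mixed triple $w$ choose also a mixed pair $x_w\subseteq w$. Put
\[
e_\nu(w)=c_w,\quad\pi_\nu(w)=x_w\qquad\text{for all $\nu\le\theta$ in $L$ with }w\subseteq u_\nu .
\]
Clauses (a)--(d) of \ref{forcing}(1) hold; for (d), a mixed triple has received just one more colour. Also:
\begin{enumerate}
\item[$\oplus$] if $\nu\le\theta$ and $w\ne w'$ have $e_\nu(w)=e_\nu(w')$, then neither is mixed.
\end{enumerate}

We check (e) at $\nu\le\theta$. Let $w\ne w'$ satisfy $e_\nu(w)=e_\nu(w')$ and $\pi_{\nu^+}(w)=\pi_{\nu^+}(w')=x$. If both lie in the same $u^\ell_\nu$, use (e) for $q^\ell$. Otherwise, by $\oplus$ we may assume $w\subseteq u^0_\nu$ and $w'\subseteq u^1_\nu$. Then $x\subseteq v$. By (iii), both $(e_\nu(w),e_{\nu^+}(w))$ and $(e_\nu(w'),e_{\nu^+}(w'))$ belong to the function $T^0_\nu(x)=T^1_\nu(x)$. Hence $e_{\nu^+}(w)=e_{\nu^+}(w')$. So $q$ is a condition.

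By symmetry it remains to show $q^0\le q$, and only levels $\nu\le\theta$ need checking. Let $x\in[u^0_\nu]^2$. Clearly $H^0_\nu(x)\subseteq H^q_\nu(x)$ and $D^0_\nu(x)\subseteq D^q_\nu(x)$.

Suppose $\pi_\nu(w)=x$. As $x$ is not mixed, neither is $w$. If $w\subseteq u^0_\nu$, then $e_\nu(w)\in H^0_\nu(x)$. If $w\subseteq u^1_\nu$, then $x\subseteq v$ and $e_\nu(w)\in H^1_\nu(x)=H^0_\nu(x)$.

Suppose $w,w'$ put a colour into $D^q_\nu(x)$. By $\oplus$ neither is mixed. If one of them lies in $u^0_\nu$, then so does the other, because $w\triangle w'=x$; so the colour is in $D^0_\nu(x)$. Otherwise both lie in $u^1_\nu$. Then $x\subseteq v$, and the colour is in $D^1_\nu(x)=D^0_\nu(x)$.
\end{proof}

\begin{claim}\label{generic}
$\bfP(\kappa,\lambda)$ adds a $\kappa$-resolution of $\lambda$.
\end{claim}

\begin{proof}
We first show that for each $a<\lambda$ the conditions with $a\in u_\kappa$ are dense. Suppose $a\notin u^p_\kappa$. By \ref{forcing}(1)(a) there is $\theta\in L$ with $a\in u^p_{\theta^+}\setminus u^p_\theta$. Let $p'$ agree with $p$ at levels $>\theta$ and have $u_\nu=\{a\}$ for $\nu\le\theta$. Then $p'$ is a condition, and \ref{amalg} applies to $p,p'$ with $v=\varnothing$.

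So a generic filter $G$ gives functions $e_\theta,\pi_\theta$ on all of $[\lambda]^3$, for every $\theta\in L$. Compute $H_\kappa(x)$ and $D_\kappa(x)$ from these functions. By the definition of the order, they equal $H^p_\kappa(x)$ and $D^p_\kappa(x)$ for any $p\in G$ with $x\subseteq u^p_\kappa$. In particular they have at most $\kappa$ elements. For each pair $x$ fix a one-to-one $g_x:H_\kappa(x)\to\kappa$.

Let $w$ be a triple. Define $\theta_1$ by $e_\kappa(w)\in C_{\theta_1}$. As long as $\theta_j\le\lambda$, define $\theta_{j+1}$ by $e_{\theta_j^+}(w)\in C_{\theta_{j+1}}$. These levels increase strictly, so by \ref{forcing}(1)(d) we reach $\theta_m=\lambda^+$ for some finite $m=m(w)$. By \ref{forcing}(1)(c), $(e_\nu(w),\pi_\nu(w))$ is constant on $L\cap[\kappa,\theta_1]$ and on each $L\cap(\theta_j,\theta_{j+1}]$. Put
\[
s_j(w)=e_{\theta_j}(w),\quad x_j(w)=\pi_{\theta_j}(w)\quad(1\le j\le m),\qquad s_0(w)=g_{x_1(w)}(s_1(w)).
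\]
The last definition makes sense, since $s_1(w)=e_\kappa(w)$ and $x_1(w)=\pi_\kappa(w)$. Note that $s_j(w)$ determines $\theta_j$ for $j\ge1$.

Clauses (a) and (b) of \ref{res} are clear. Clause (c) holds for $j=0$ because $g_x$ is one-to-one, and for $j\ge1$ by \ref{forcing}(1)(e) at $\theta_j$. If $w\sim_jw'$ with $j\ge1$, then $e_\nu(w)=e_\nu(w')$ for all $\nu\le\theta_j$ in $L$. Hence $D(x)\subseteq\kappa\cup D_\kappa(x)$, which gives (d).
\end{proof}

\begin{theorem}\label{preserve}
For $i<\delta$ let $\kappa_i\le\mu_i$ be levels, with $\mu_i$ uncountable and $\mu_i<\kappa_j$ for $i<j$. Then the full support product $\bfP=\prod_{i<\delta}\bfP(\kappa_i,\mu_i)$ preserves cofinalities, and hence cardinals.
\end{theorem}

\begin{proof}
We read $\le_\theta$, $*_\theta$ and unions coordinatewise, so \ref{easy}(1),(2) apply to $\bfP$.

\smallskip\noindent\underline{Stage A}: For a level $\theta$, the product of the factors with $\mu_i<\theta$ has cardinality $\le\theta$.

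Indeed, if there is such a factor then $\theta=\chi^+$ for some $\chi$. There are at most $\chi$ such factors, each of cardinality $\le\chi$, and $2^\chi=\theta$.

\smallskip\noindent\underline{Stage B}: Let $\theta$ be a level. Suppose $q_\xi\in\bfP$ for $\xi<\theta^+$, and $q_\xi$ extends $q_\zeta$ above $\theta$ whenever $\zeta<\xi$. Then two of the $q_\xi$ are compatible.

In the coordinates with $\theta<\kappa_i$ the sequence is increasing. By Stage A we may thin it out so that it is constant in the coordinates with $\mu_i<\theta$. At most one coordinate remains, one with $\kappa_i\le\theta\le\mu_i$. We work in that coordinate and omit $i$.

As $\theta^{<\theta}=\theta$, we may assume that the sets $u^{q_\xi}_\theta$ form a $\Delta$-system with root $v$. Each $q_\xi$ extends $q_0$ at $\theta^+$, and $v\subseteq u^{q_0}_{\theta^+}$. So the set
\[
Z=C_{\le\theta}\cup\{e^{q_\xi}_{\theta^+}(w):w\in[v]^3\}\cup\bigcup_{x\in[v]^2}\big(H^{q_\xi}_{\theta^+}(x)\cup D^{q_\xi}_{\theta^+}(x)\big)
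\]
does not depend on $\xi$. It has cardinality $\theta$.

By \ref{forcing}(1)(c) and \ref{easy}(3), every colour in the $\theta$-trace of $q_\xi$ on $v$ belongs to $Z$. The trace involves fewer than $\theta$ levels, pairs and triples, and each set in it has cardinality $<\theta$. So there are at most $\theta^{<\theta}=\theta$ possible traces. Choose $\zeta<\xi$ with the same trace. By \ref{easy}(1) and $\odot$, the condition $q_\zeta*_\theta q_\xi$ extends $q_\zeta$ and has the same trace. By \ref{amalg} it is compatible with $q_\xi$.

\smallskip\noindent\underline{Stage C}: Let $\theta$ be a level, $p\in\bfP$, and $\dot\gamma$ a name of an ordinal. Then there are $q\ge_\theta p$ and a set $Y$ with $|Y|\le\theta$ such that $q\Vdash\dot\gamma\in Y$.

Suppose not. We choose $p_\xi,q_\xi,\gamma_\xi$ for $\xi<\theta^+$, with the $p_\xi$ being $\le_\theta$-increasing. Let $p_0=p$, and take unions at limits, using \ref{easy}(2). By our assumption $p_\xi$ does not force $\dot\gamma\in\{\gamma_\zeta:\zeta<\xi\}$. So some $q_\xi\ge p_\xi$ forces $\dot\gamma=\gamma_\xi$ for a new ordinal $\gamma_\xi$. Let $p_{\xi+1}=p_\xi*_\theta q_\xi$.

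For $\zeta<\xi$ we have $p_{\zeta+1}\le q_\xi$, so $q_\xi$ extends $q_\zeta$ above $\theta$. But the $q_\xi$ are pairwise incompatible, contrary to Stage B.

\smallskip\noindent\underline{Stage D}: Let $\rho$ be an infinite regular cardinal, $p\in\bfP$, and $\dot f$ a name of a function from $\rho$ to the ordinals. Then some $q\ge p$ forces the range of $\dot f$ into a ground model set of cardinality $\le\rho$.

If $\rho$ is a level, let $\theta_\xi=\rho$ for all $\xi<\rho$. Otherwise $\rho$ is inaccessible, and we let $\theta_\xi=\aleph_{\xi+1}<\rho$. Start with $p_0=p$. By Stage C choose $p_{\xi+1}\ge_{\theta_\xi}p_\xi$ forcing $\dot f(\xi)\in Y_\xi$, where $|Y_\xi|\le\theta_\xi$. At limits $\xi\le\rho$ take unions.

We check that \ref{easy}(2) applies to these unions. At a level $\nu>\rho$ we are taking a union of fewer than $\nu$ sets. If $\rho$ is a level, nothing changes at levels $\le\rho$. If $\rho$ is inaccessible, nothing changes at level $\aleph_0$, and the component at a level $\nu=\aleph_{\zeta+1}<\rho$ is constant from $p_\zeta$ on, where $\zeta<\nu$. In all cases the union at level $\nu$ has cardinality $<\nu$. Now $q=p_\rho$ and $\bigcup_{\xi<\rho}Y_\xi$ are as required.

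\smallskip
Finally, suppose a regular cardinal of $\bfV$ acquires a smaller cofinality $\rho$. Then $\rho$ is regular in $\bfV$, and Stage D gives a contradiction.
\end{proof}

\section{The possible values}

\begin{theorem}\label{fixed}
Assume $\GCH$. For every infinite $\lambda$, some cofinality preserving forcing adds a model $M$ on $\lambda^+$, with countably many relations, such that $r(M)\le\omega+2$. So it forces $\lambda^+<\lambda_{\omega+3}(\aleph_0)$.
\end{theorem}

\begin{proof}
Use $\bfP(\aleph_0,\lambda^+)$. Apply \ref{preserve} with one factor, then \ref{generic} and \ref{finite}. The last sentence follows from \ref{basic}(2) and \ref{old}(1).
\end{proof}

\begin{remark}\label{sharp}
In ZFC, $\lambda_{\omega+1}(\aleph_0)\le\aleph_{\omega+1}$. Otherwise \ref{basic}(3) gives a model $M$ on $\aleph_{\omega+1}$, with countable vocabulary, such that $r(M)\le\omega$. For some $n$ there is a set $A$ of $\aleph_\omega$ points $a$ with $r(\{a\},M)\le n$. Restrict to $A$ all relations defined in $M$ by quantifier free formulas without parameters. Tests can only lose answers, so the resulting model has finite rank. This contradicts \ref{old}(4).
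\end{remark}

To reach a prescribed value exactly, we resolve one interval of cardinals at a time, keeping the target a strong limit.

\begin{theorem}\label{values}
Assume $\GCH$. Let $\kappa$ be an infinite cardinal and $\Theta$ a limit cardinal of cofinality $\kappa^+$. Then there is a $\kappa^{++}$-complete, cofinality preserving forcing $\bfP$ such that in $\bfV^{\bfP}$:
\begin{enumerate}
\item[(a)] $\lambda_{\kappa^+}(\kappa)=\beth_{\kappa^+}(\kappa)=\Theta$;
\item[(b)] $2^\mu=\mu^+$ for all $\mu\ge\Theta$;
\item[(c)] every $\kappa^+$-c.c.\ forcing forces $\lambda_{\kappa^+}(\kappa)=\Theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
By induction on $i<\kappa^+$ choose successor cardinals $\kappa_i\le\mu_i<\Theta$ such that
\[
\kappa_0=\kappa^{++},\qquad\kappa_i=\big(\sup_{j<i}\mu_j\big)^+\ \text{ for }i>0,\qquad\sup_{i<\kappa^+}\mu_i=\Theta .
\]
Let $\bfP=\prod_{i<\kappa^+}\bfP(\kappa_i,\mu_i)$, with full support. It is $\kappa^{++}$-complete by \ref{easy}(2), and it preserves cofinalities by \ref{preserve}.

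Fix $i$. The product of the factors after $i$ is $\mu_i^+$-complete. The product of the others has cardinality $\le\mu_i$, by Stage A of \ref{preserve}. Forcing with them in this order and counting names, we get $2^{\mu_i}=\mu_i^+$ in $\bfV^{\bfP}$. So there $\Theta$ is a strong limit of cofinality $\kappa^+$, and hence $\beth_{\kappa^+}(\kappa)\le\Theta$. No $\kappa^+$-sequences of ordinals are added, so $2^\Theta=\Theta^{\kappa^+}=\Theta^+$. As $|\bfP|\le\Theta^+$, counting names gives the rest of (b).

Work in $\bfV^{\bfP}$, and let $\Lambda=\lambda_{\kappa^+}(\kappa)$. We show $\mu_i<\Lambda$ by induction on $i<\kappa^+$. By \ref{old}(2), $\Lambda$ is a limit cardinal of cofinality $\kappa^+$. With the induction hypothesis this gives $\kappa_i<\Lambda$. By \ref{generic}, the $i$-th factor adds a $\kappa_i$-resolution of $\mu_i$, and it remains one in $\bfV^{\bfP}$. So $\mu_i<\Lambda$ by \ref{step}. Using \ref{old}(3), we obtain
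\[
\Theta\le\Lambda\le\beth_{\kappa^+}(\kappa)\le\Theta ,
\]
which is (a).

In a further $\kappa^+$-c.c.\ extension we have $\lambda_{\kappa^+}(\kappa)\le\Theta$ by \ref{old}(3). The reverse inequality follows from \ref{basic}(4) and the absoluteness of $r$.
\end{proof}

By \ref{old}(2), no other values of $\lambda_{\kappa^+}(\kappa)$ are possible.

\section{Borel sets and models}

We write $\lambda_\alpha$ for $\lambda_\alpha(\aleph_0)$. The link with squares and sentences is given by the following results.

\begin{fact}[Shelah {\cite[1.12, 1.13, 1.15, 2.1]{Sh522}}]\label{borel}
Let $\mu$ be an infinite cardinal.

\noindent 1) If $\mu\ge\lambda_{\omega_1}$, then $\otimes_\mu$ and $\otimes'_\mu$ hold.

\noindent 2) If $\mu=\mu^{\aleph_0}<\lambda_{\omega_1}$, then some c.c.c.\ forcing makes $2^{\aleph_0}=\mu$ and adds an $F_\sigma$ set containing a $\mu$-square and no perfect square.

\noindent 3) If $\MA$ holds, $\mu<2^{\aleph_0}$ and $\mu<\lambda_{\omega_1}$, then $\otimes_\mu$ fails.
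\end{fact}

The next claim is the version for $r$ of \cite[2.3]{Sh522}.

\begin{claim}\label{sentence}
For each countable vocabulary $\tau$ and $\alpha<\omega_1$ there is a sentence $\psi_{\tau,\alpha}\in L_{\omega_1,\omega}(\tau)$ whose models are exactly the $\tau$-models $M$ with $r(M)\le\alpha$. All of them have cardinality $<\lambda_{\alpha+1}$.
\end{claim}

\begin{proof}
There are only countably many quantifier free formulas. So, by induction on $\beta<\omega_1$, the statement ``$y_0,\dots,y_n$ are distinct and $r(\{y_0,\dots,y_n\},M)\ge\beta$'' is expressed by a formula of $L_{\omega_1,\omega}(\tau)$. Let $\psi_{\tau,\alpha}$ say that no tuple satisfies this for $\beta=\alpha$. The bound on the cardinality follows from \ref{basic}(2) and \ref{old}(1).
\end{proof}

\begin{theorem}\label{main}
Assume $\GCH$. Let $\Theta$ be a limit cardinal of cofinality $\aleph_1$, and let $\chi>\Theta$ be regular. In some cofinality preserving extension we have $\MA$, $2^{\aleph_0}=\chi$, $\lambda_{\omega_1}=\Theta$, and for every infinite $\mu$,
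\[
\otimes_\mu\iff\otimes'_\mu\iff\mu\ge\Theta .
\]
\end{theorem}

\begin{proof}
Apply \ref{values} with $\kappa=\aleph_0$. By clause (b) there, $\chi^{<\chi}=\chi$ in the extension. So the usual c.c.c.\ iteration then forces $\MA$ and $2^{\aleph_0}=\chi$. By clause (c) we still have $\lambda_{\omega_1}=\Theta$.

For $\mu\ge\Theta$ both statements hold by \ref{borel}(1). Let $\mu<\Theta$. Then $\otimes_\mu$ fails by \ref{borel}(3). By \ref{basic}(4), some $\psi_{\tau,\alpha}$ has a model of cardinality $\mu$. By \ref{sentence}, all its models have cardinality below $\Theta<2^{\aleph_0}$. So $\otimes'_\mu$ fails.
\end{proof}

\begin{conclusion}\label{cont}
Assume $\GCH$.

\noindent 1) Let $\mu$ be a cardinal of uncountable cofinality. In some cofinality preserving extension, $2^{\aleph_0}=\mu$ and some $F_\sigma$ set contains a $2^{\aleph_0}$-square but no perfect square.

\noindent 2) There is a single sentence $\psi\in L_{\omega_1,\omega}$ with the following property. For every infinite $\mu$, in some cofinality preserving extension satisfying $\MA+2^{\aleph_0}>\mu$, the sentence $\psi$ has a model of cardinality $\mu$ and none of cardinality $2^{\aleph_0}$.
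\end{conclusion}

\begin{proof}
1) Apply \ref{values} with $\kappa=\aleph_0$ and $\Theta=\mu^{+\omega_1}$. No countable sequences of ordinals are added, so $\mu=\mu^{\aleph_0}<\lambda_{\omega_1}$ in the extension. Now use \ref{borel}(2).

2) Let $\tau$ have $\aleph_0$ predicates of each arity, and let $\psi=\psi_{\tau,\omega+2}$. In the extension $\bfV_1$ given by \ref{fixed}, $\psi$ has a model of cardinality $\mu^+$; unused predicates are interpreted as empty. By the downward L\"owenheim--Skolem theorem it has one of cardinality $\mu$. Now force $\MA+2^{\aleph_0}>(\beth_{\omega_1})^{\bfV_1}$ by a c.c.c.\ forcing. These remain models of $\psi$, and $\lambda_{\omega_1}<2^{\aleph_0}$ by \ref{old}(3). By \ref{sentence}, every model of $\psi$ is smaller than the continuum.
\end{proof}

\begin{discussion}
Two related questions are not settled here.

\noindent 1) By \ref{fixed} and \ref{sharp}, the first $\alpha$ for which $\lambda_\alpha$ can be made arbitrarily large while preserving cardinals is $\omega+2$ or $\omega+3$. For $\omega+2$ one needs all pairs to have finite rank. The proof of \ref{amalg} does not adapt to colourings of pairs, because a mixed pair has no mixed proper subset.

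\noindent 2) Shelah also asks, in \cite[\S1]{Sh702}, whether a Borel set containing a rectangle with both sides of size $\aleph_{\omega_1}$ must contain a perfect rectangle. That problem is governed by a different rank \cite[\S4]{Sh522}, which sees only pairs with one point on each side. Our colourings of triples give no bound on it.
\end{discussion}

\end{document}
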